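\documentclass[final,1p,times]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\cE{\mathcal E}
\def\tr{\operatorname{tr}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\begin{frontmatter}
\title{Unique continuation with supercritical conductivities, magnetic potentials and drifts in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unique continuation from open sets, with H\"older propagation of smallness, for elliptic equations in $\R^n$, $n\ge3$, having a uniformly elliptic scalar conductivity in $W^{1,p}$, and a real magnetic potential and a divergence-free drift in $L^p$, whenever $p>n-\min\{1/2,4/n\}$. Hence the scale invariant exponent $p=n$ in Wolff's theorem is not the threshold for these equations, in any dimension. The result is deduced from a theorem on the solutions of $|\Delta u|\le f|\nabla u|+f^2|u|$, $f\in L^p$, which obey a maximum principle.
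\end{abstract}

\begin{keyword}
Unique continuation \sep Carleman estimates \sep Acoustic equation \sep Magnetic Schr\"odinger operators
\MSC[2020] 35B60\sep 35J15\sep 35J10\sep 35P25
\end{keyword}
\end{frontmatter}

\section{Introduction.}

This paper is concerned with unique continuation for the equation
\be\label{eq}
-(\nabla-iA)\cdot\gamma\,(\nabla-iA)u+b\cdot\nabla u+Vu=0
\ee
in a connected open set $\Omega\subseteq\R^n$, $n\ge 3$, when the coefficients are more singular than scaling allows. The conductivity $\gamma$ is a scalar function bounded between two positive constants, $A$ is a real magnetic potential, $b$ is a real divergence-free drift and $V$ is a potential. The model case is the time-harmonic acoustic equation, where $A=b=0$ and $1/\gamma$ is the density. One asks whether a solution which vanishes on a non-empty open set vanishes identically.

Let us first recall the usual reduction. Expanding the derivatives in \eqref{eq}, in a gauge where $\nabla\cdot A=0$, one finds
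\be\label{ineq}
|\Delta u|\le f\,|\nabla u|+f^2\,|u|\,,\qquad f=C\big(|\nabla\gamma|+|A|+|b|+|V|^{1/2}\big)\,.
\ee
The scale invariant hypothesis for \eqref{ineq} is $f\in L^n$. Under this hypothesis unique continuation was proved by Jerison and Kenig \cite{JK} in the absence of the gradient term, and by Wolff \cite{W} in general. Refinements are given in \cite{LW,KT1} and quantitative versions in \cite{MV,CET}. As regards the inequality \eqref{ineq}, the Lebesgue exponent is optimal: following the example with $V\in L^1$ in \cite{KN}, Koch and Tataru \cite{KT2} constructed compactly supported solutions with $f\in L^p$, for any $p<n$.

Such examples leave the question open for \eqref{eq}, since the conductivity equation, for instance, has no compactly supported solutions. It is known that a scalar conductivity behaves better than a general coefficient. In the H\"older scale, Jeznach \cite{J} proved unique continuation for $\gamma\in C^{a}$, $a>2/3$; see also \cite{Hold}. In Calder\'on's problem with full data, the hypothesis $\gamma\in W^{1,n}$, reached in \cite{Hab} for $n=3,4$, has been lowered to $\gamma\in W^{1,2}$ in \cite{CJLT}. However, the best exponent we know of in the literature for unique continuation with $\gamma\in W^{1,p}$, $A\in L^p$ or $b\in L^p$ is still $p=n$. Notice that, when $p<n$, the conductivity may be discontinuous on a dense set.

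Here we go below $p=n$ in every dimension. The structure of \eqref{eq} enters only through a maximum principle. Setting
\be\label{pn}
p_n:=n-\min\Big\{\frac12\,,\frac4n\Big\}\,,
\ee
we show that, for any non-empty open $\omega\subset\Omega$ and any compact $D\subset\Omega$,
$$
\begin{cases}\text{\eqref{ineq} with } f\in L^p,\ p>p_n\\ \text{maximum principle for }|u|\end{cases}
\Longrightarrow\quad
\|u\|_{L^\infty(D)}\le C\,\|u\|_{L^\infty(\omega)}^{\vartheta}\|u\|_{L^\infty(\Omega)}^{1-\vartheta}\,.
$$
The precise statement is Theorem \ref{main}. It applies to \eqref{eq} whenever $\nabla\gamma,A,b\in L^p$, $V\in L^{p/2}$ and the negative part of $\operatorname{Re}V$ is subcritical (see Theorem \ref{appl}). We do not claim that $p_n$ is optimal.

Let us describe the proof. A Carleman estimate with a weight $\Phi$ prevents $e^{\Phi}|u|$ from having an interior maximum. If $p<n$, such an estimate breaks down near the points where $f$ concentrates. We therefore add to $\Phi$ a potential of the measure $f^p\,dx$. The resulting weight is no longer convex, but it is subharmonic on every $2$-plane, and this suffices. By the computation behind the $\cos\pi\rho$ theorem of Wiman and Valiron (see \cite[Chapter 3]{B}), any point where the measure has dimension less than $1/2$ is surrounded by a sphere on which $\Phi$ is much larger. The maximum principle then keeps the maximum of $e^\Phi|u|$ away from these points. Two cases can occur at the maximum point. If the added term has not increased $|\nabla\Phi|$ too much, a variant of Wolff's lemma \cite{W} gives a contradiction. Otherwise, a rescaling reproduces the initial situation with a coefficient which is smaller by a power of the Carleman parameter. The second case can occur only finitely many times.

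Carleman weights depending on the coefficients and on the solution are used in \cite{KT1}. The function spaces of Section 3 are those of Haberman and Tataru \cite{HT}, and we estimate them through the restriction theorem as in \cite{KRS,Hab}. For functions which are subharmonic on planes we refer to \cite{HL}.

The plan is the following. Section 2 contains the local regularity estimates and Section 3 the Carleman estimate. They are combined in Section 4 into a criterion which excludes maximum points. The weights are constructed in Section 5. The result for the inequality \eqref{ineq} is proved in Section 6, and it is applied to equation \eqref{eq} and to acoustic scattering in Section 7.

\section{Differential inequalities with a maximum principle.}

We write $B(x,r)$ for open balls and $B_r:=B(0,r)$. Solutions are complex-valued. Given $\kappa\ge1$, we say that $u\in H^1_{loc}(\Omega)$ obeys the maximum principle with constant $\kappa$ whenever
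\be\label{MP}
\|u\|_{L^\infty(B)}\le\kappa\,\|u|_{\partial B}\|_{L^\infty(\partial B)}\quad\text{for every ball $B$ with }\overline B\subset\Omega\,,
\ee
where $u|_{\partial B}$ is the trace. Until Theorem \ref{main} we fix $\kappa$ and $p\in(p_n,n)$, and we set
$$
\delta:=n-p\,,\qquad \sigma:=\frac{2p}{n+2}-1\,.
$$
By \eqref{pn},
\be\label{expo}
\delta<\frac12\,,\qquad p>\frac{n+2}2\ge\frac{4n}{n+2}\,,\qquad 0<\sigma<1\,,\qquad \delta-(1-\sigma)=\frac{n\delta-4}{n+2}<0\,.
\ee
Given $0\le f\in L^p(\Omega)$, we denote by $\cS(\Omega,f)$ the set of the functions $u\in L^\infty(\Omega)\cap H^1_{loc}(\Omega)\cap W^{2,p/2}_{loc}(\Omega)$ which satisfy \eqref{MP} and $|\Delta u|\le f|\nabla u|+f^2|u|$ a.e. The rescaled function $u(x_0+r\,\cdot)$ belongs to the class with coefficient $f_r:=rf(x_0+r\,\cdot)$, and
\be\label{scal}
\int_{E}f_r^p=r^{-\delta}\int_{x_0+rE}f^p\,.
\ee
We use the Gagliardo--Nirenberg and Calder\'on--Zygmund inequalities in the combined form
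\be\label{GN}
\|\nabla z\|_{2r}^2\lesssim\|z\|_\infty\|\nabla^2z\|_r\lesssim\|z\|_\infty\|\Delta z\|_r\,,\qquad 1<r<\infty\,,
\ee
for compactly supported $z$.

\begin{remark}\label{boot}
Let $u\in L^\infty\cap H^1_{loc}$, with $\Delta u\in L^1_{loc}$, satisfy the differential inequality with $f\in L^{s}$, $s>p$. Then $u\in W^{2,p/2}_{loc}$. Indeed, if $\nabla u\in L^q_{loc}$ with $2\le q<s$, then $\Delta u\in L^r_{loc}$, where $1/r=1/s+1/q$. Hence $u\in W^{2,r}_{loc}$ and, by \eqref{GN}, $\nabla u\in L^{2r}_{loc}$. Iterating from $q=2$, the exponents $r$ increase to $s/2$.
\end{remark}

\begin{lemma}\label{reg}
Let $u\in\cS(B_2,f)$. Then, for $1\le s<t<2$,
\be\label{grad}
\|\nabla u\|_{L^p(B_s)}\lesssim\frac{1+\|f\|_p}{t-s}\,\|u\|_{L^\infty(B_t)}\,.
\ee
Moreover, with a constant which also depends on an upper bound for $\|f\|_p$,
\be\label{moser}
\|u\|_{L^\infty(B_1)}+\|\nabla u\|_{L^p(B_1)}\lesssim\|u\|_{L^2(B_2)}\,.
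\ee
\end{lemma}

\begin{proof}
Normalize $\|u\|_{L^\infty(B_t)}=1$ and set $G(r):=\|\nabla u\|_{L^p(B_r)}$, which is finite by \eqref{GN}. Given $s\le r<r'\le t$, apply \eqref{GN} with exponent $p/2$ to $\chi u$, where $\chi$ is a cut-off between $B_r$ and $B_{r'}$. Setting $d:=(1+\|f\|_p)/(r'-r)$, one gets $G(r)^2\lesssim d\,G(r')+d^2$. Thus $G(r)\le\frac12G(r')+Cd$, and the standard iteration lemma \cite[Lemma 6.1]{G} gives \eqref{grad}.

Since $p>n-1$, there is $\lambda\in(0,1)$ such that $\|g\|_\infty\lesssim\|g\|_{W^{1,p}}^{\lambda}\|g\|_2^{1-\lambda}$ on the spheres $\partial B_r$, $1\le r\le2$. Choose $r\in(s,(s+t)/2)$ by Fubini's theorem. Then \eqref{MP} and \eqref{grad} yield
$$
\|u\|_{L^\infty(B_s)}\lesssim(t-s)^{-C}\|u\|_{L^\infty(B_t)}^{\lambda}\|u\|_{L^2(B_2)}^{1-\lambda}\,.
$$
By Young's inequality and the iteration lemma, $\|u\|_{L^\infty(B_{3/2})}\lesssim\|u\|_{L^2(B_2)}$. Together with \eqref{grad}, this proves \eqref{moser}.
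\end{proof}

\section{A Carleman estimate with $2$-convex weights.}

Given a $2$-plane $\Pi\subset\R^n$, let $\tr_\Pi$ denote the trace of the restriction to $\Pi$ of a quadratic form. A real continuous function $\psi$ is {\it $2$-convex} if $\tr_\Pi\nabla^2\psi\ge0$, in the sense of distributions, for every $\Pi$. It is {\it strictly $2$-convex} if $\psi-c|x|^2$ is $2$-convex for some $c>0$. The class of $2$-convex functions is stable under sums, mollification and uniform limits.

In this section $Q$ is a fixed strictly $2$-convex quadratic polynomial, $U'\Subset U$ are fixed balls centered at $x_*$, and
\be\label{hypPhi}
\Phi(x)=v\cdot x+NQ(x)\,,\qquad N\le T\,,\qquad c_0T\le|\nabla\Phi|\le T/c_0\ \text{ on }U\,.
\ee
The parameter $N$ is sufficiently large, and constants do not depend on $v$, $N$, $T$. We set $P_\Phi:=-e^\Phi\Delta e^{-\Phi}$, $\xi_*:=\nabla\Phi(x_*)$ and
$$
P(\xi):=|\xi|^2-|\xi_*|^2+2i\,\xi_*\!\cdot\xi\,,\qquad
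\|w\|_X^2:=\int(|P(\xi)|+T)\,|\widehat w(\xi)|^2d\xi\,.
$$
The dual norm is denoted by $\|\cdot\|_{X^*}$. Since $T^2+|\xi|^2\lesssim T(|P|+T)$, one has
\be\label{XH1}
T\|w\|_2+\|\nabla w\|_2\lesssim T^{1/2}\|w\|_X\,.
\ee
Since $|P(\xi+\eta)|+T\lesssim(1+|\eta|)^2(|P(\xi)|+T)$, multiplication by a fixed function in $C_c^\infty$ is uniformly bounded in $X$.

\begin{lemma}\label{carl}
If $w\in H^1(\R^n)$ is supported in $U'$, then $\|w\|_X\lesssim N^2\|P_\Phi w\|_{X^*}$.
\end{lemma}

\begin{proof}
At first we show that
\be\label{L2}
T\|w\|_2+\|\nabla w\|_2\lesssim\|P_\Phi w\|_2\,,\qquad w\in H^2_{comp}(U)\,.
\ee
Write $P_\Phi=P_s+P_a$, with $P_s:=-\Delta-|\nabla\Phi|^2$ and $P_a:=2\nabla\Phi\cdot\nabla+\Delta\Phi$. Setting $H:=\nabla^2Q$, integration by parts gives
$$
\|P_\Phi w\|_2^2=\|P_sw\|_2^2+\|P_aw\|_2^2+4NI\,,\qquad I:=\int H(\nabla w,\nabla\bar w)+H(\nabla\Phi,\nabla\Phi)|w|^2\,.
$$
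Let $\nu:=\nabla\Phi/|\nabla\Phi|$, $a:=H(\nu,\nu)$ and $c:=\min_\Pi\tr_\Pi H>0$. Then $|\nabla a|\lesssim N/T\le1$. Splitting $Y\in\mathbb C^n$ along $\nu$ and $\nu^\perp$, one gets $H(Y,\bar Y)\ge(c-a)|Y|^2-C|\nu\cdot Y||Y|$. Hence
$$
I\ge\frac c2\int\big(|\nabla w|^2+|\nabla\Phi|^2|w|^2\big)-\int\Big(a-\frac c2\Big)\big(|\nabla w|^2-|\nabla\Phi|^2|w|^2\big)-C\|\partial_\nu w\|_2\|\nabla w\|_2\,.
$$
Pairing $P_sw$ with $(a-c/2)w$ shows that the second integral is $O\big((\|P_sw\|_2+\|\nabla w\|_2)\|w\|_2\big)$. Moreover $\|\partial_\nu w\|_2\lesssim T^{-1}\|P_aw\|_2+\|w\|_2$. Thus the errors contribute to $4NI$ at most
$$
\|P_sw\|_2^2+\|P_aw\|_2^2+C\big(T^2\|w\|_2^2+\|\nabla w\|_2^2\big)\,,
$$
and \eqref{L2} follows for large $N$.

Now let $F:=P_\Phi w$, with $\|F\|_{X^*}=1$. Take $\chi\in C_c^\infty(U)$ equal to $1$ on $U'$ and define
$$
w_1:=\chi\,\frac{\overline{P}(D)}{|P(D)|^2+T^2}\,F\,,\qquad w_2:=w-w_1\,.
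$$
Then $\|w_1\|_X\lesssim1$. On $U$, the operators $P_\Phi-P(D)$ and $[P(D),\chi]$, applied to a function $g$, are bounded pointwise by $CN(T|g|+|\nabla g|)$. Furthermore $\|T^2(|P(D)|^2+T^2)^{-1}F\|_2\lesssim T^{1/2}$. By \eqref{XH1} and $\chi F=F$, it follows that $\|P_\Phi w_2\|_2\lesssim NT^{1/2}$. In particular $w_2\in H^2_{comp}(U)$, and \eqref{L2} gives $T\|w_2\|_2+\|P(D)w_2\|_2\lesssim N^2T^{1/2}$. Therefore $\|w_2\|_X\lesssim N^2$.
\end{proof}

The next lemma is stated after the dilation $x\mapsto Tx$. Up to a constant factor, this turns $\|\cdot\|_X$ into the norm $\|\cdot\|_{\tilde X}$ with weight $|\tilde P|+1/T$, where $\tilde P(\xi):=T^{-2}P(T\xi)$. Given a cube $\Box$ of the unit lattice, $\Box^*$ denotes the concentric ball of radius $2n$.

\begin{lemma}\label{cubes}
Let $q:=2p/(p-1)$. For any family $\mathcal Q$ of at most $L$ cubes of the unit lattice,
$$
\Big(\sum_{\Box\in\mathcal Q}\|g\|_{H^1(\Box^*)}^q\Big)^{1/q}\lesssim L^{\sigma/(2p)}\,\|g\|_{\tilde X}\,.
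$$
\end{lemma}

\begin{proof}
Let $\|g\|_{\tilde X}=1$. The part of $g$ with spectrum in $\{|\tilde P|+1/T\gtrsim1\}$ is bounded in $H^1$. Since $q>2$, it satisfies the estimate. The remaining part is a sum, over small dyadic $t$, of functions $g_t$ with spectrum in $\{t\le|\tilde P|+1/T<2t\}$, and $\|g_t\|_2\lesssim t^{-1/2}$.

The spectrum of $g_t$ lies within distance $O(t)$ of a sphere in the hyperplane $\xi_*^\perp$, whose radius is comparable to $1$. Let $2^*:=2n/(n-2)$. The Stein--Tomas theorem in $\xi_*^\perp\simeq\R^{n-1}$, i.e. the $L^2(\mathbb S^{n-2})\to L^{2^*}(\R^{n-1})$ extension bound (see \cite[Chapter IX]{S}), and Bernstein's inequality in the direction $\xi_*$ give
$$
\|g_t\|_{2^*}\lesssim t^{1/2}\,t^{1/n}\|g_t\|_2\lesssim t^{1/n}\,.
$$
As $g_t$ has bounded spectrum, the $\ell^r$ norm of the sequence $\|g_t\|_{H^1(\Box^*)}$ is $O(\|g_t\|_r)$ for $r\ge2$. Since $2<q<2^*$, interpolation and H\"older's inequality bound its $\ell^q(\mathcal Q)$ norm by a multiple of
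$$
\min\Big\{t^{-\frac{(n+2)\sigma}{4p}}\,,\ L^{\frac1n-\frac1{2p}}\,t^{\frac1n}\Big\}\,.
$$
Both terms equal $L^{\sigma/(2p)}$ at $t=L^{-2/(n+2)}$. Summing the two geometric series concludes the proof.
\end{proof}

\section{Exclusion of maximum points.}

The weights in the next lemma are merely continuous, and no lower bound on their gradients is assumed.

\begin{lemma}\label{local}
Let $N_k\to\infty$, $v_k\in\R^n$, $T_k:=N_k+|v_k|$, and suppose that $\log T_k=o(N_k)$. Let $\Phi_k:=v_k\cdot x+N_k\psi_k$, where the continuous functions $\psi_k$ converge uniformly on $\overline B_1$ to a strictly $2$-convex function $\psi$. Let $E_k\subseteq B_1$ be measurable sets, each meeting at most $L_k$ cubes of the lattice of side $1/T_k$. Suppose that
\be\label{small}
T_k^\delta\int_{B_1}f_k^p\le1\,,\qquad N_k^{2p}\,T_k^\delta L_k^\sigma\int_{E_k}f_k^p\to0\,.
\ee
Then there is no sequence $u_k\in\cS(B_1,f_k)$ such that
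\be\label{peak}
1\le\|e^{\Phi_k}u_k\|_{L^\infty(B_r)}\le2\quad\text{for all }0<r\le1\,,\qquad
\|e^{\Phi_k}\Delta u_k\|_{L^{p/2}(B_1\setminus E_k)}\le e^{-N_k/2}\,.
\ee
\end{lemma}

\begin{proof}
Suppose that such a sequence exists. Passing to a subsequence, either $|v_k|/N_k\to\infty$ or $v_k/N_k\to v_\infty$. As in the theory of viscosity solutions (see \cite[Section 6]{CIL}), we introduce the upper semicontinuous function
$$
h(x):=\lim_{r\downarrow0}\,\limsup_{k\to\infty}\,\frac1{N_k}\log\|e^{v_k\cdot y}u_k(y)\|_{L^\infty(B(x,r))}\,.
$$
By \eqref{peak}, $h+\psi\le0$, with equality at the origin.

We claim that there are $x_*\in B_{1/2}$ and a strictly $2$-convex quadratic polynomial $Q$ such that $h+Q$ has a strict local maximum at $x_*$ and
\be\label{touch}
(h+\psi)(x_*)>-\frac18\,,\qquad |v_k+N_k\nabla Q(x_*)|\gtrsim T_k\quad\text{for large }k\,.
\ee
Let $\tilde\psi$ be a mollification of $\psi$ minus a small fixed multiple of $|x|^2$, so that $\tilde\psi$ is strictly $2$-convex. If the mollification is fine enough, $h+\tilde\psi$ attains its maximum over $\overline B_{1/2}$ at an interior point $x_1$, where $h+\psi>-1/8$. Let $Q_1$ be the second order Taylor polynomial of $\tilde\psi$ at $x_1$ minus a small multiple of $|x-x_1|^2$. Then $x_1$ is the only maximum point of $h+Q_1$ in a closed ball $D$ centered at $x_1$. The pair $(x_1,Q_1)$ proves the claim, unless $v_k/N_k\to-\nabla Q_1(x_1)$.

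In the latter case, let $e$ be a unit eigenvector of $\nabla^2Q_1$ with eigenvalue $\lambda>0$. For $t>0$, let $y_t$ be a maximum point of $h+Q_1+t\,e\cdot x$ in $D$. Comparing the values at $y_t$ and at $x_1$, one gets $e\cdot(y_t-x_1)\ge0$, and also $y_t\to x_1$, $h(y_t)\to h(x_1)$ as $t\downarrow0$. Moreover
$$
e\cdot\big(v_\infty+\nabla Q_1(y_t)+te\big)=\lambda\,e\cdot(y_t-x_1)+t>0\,.
$$
So the claim holds, for small $t$, with $x_*=y_t$ and with $Q$ equal to $Q_1+t\,e\cdot x$ minus a small multiple of $|x-y_t|^2$.

Adding a constant to $Q$, we can suppose that $(h+Q)(x_*)=0$. We drop the index $k$ and set $\Phi:=v\cdot x+NQ$. By \eqref{touch}, there is a ball $U\subset B_{1/2}$, centered at $x_*$, on which \eqref{hypPhi} holds, $Q-\psi\le1/4$, and $h+Q<0$ except at $x_*$. Take a concentric ball $U'\Subset U$ and $\chi\in C^\infty_c(U')$ equal to $1$ near $x_*$, and set $w:=\chi e^\Phi u$.

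We call a quantity {\it negligible} if it is $O(e^{-cN})$ for some $c>0$. Powers of $T$ do not affect this property. By the definition of $h$, the function $e^\Phi u$ is negligible in $L^\infty$ on compact subsets of $U\setminus\{x_*\}$. By \eqref{scal} and the first condition in \eqref{small}, Lemma \ref{reg} applies uniformly on balls of radius comparable to $1/T$, and $\Phi$ has bounded oscillation on such balls. Hence $e^\Phi\nabla u$ is negligible in $L^p$ on the same compact sets. By \eqref{peak} and $Q-\psi\le1/4$, the function $e^\Phi\Delta u$ is negligible in $L^{p/2}(U\setminus E)$. By \eqref{expo}, $L^{p/2}(U)\subset H^{-1}(\R^n)$. Therefore
$$
P_\Phi w=-F+F'\,,\qquad F:=1_E\,\chi e^\Phi\Delta u\,,
$$
with $F'$ negligible in $X^*$.

To estimate $F$ we perform the dilation $x\mapsto Tx$, keeping the same names for the dilated objects. The pairing $\int F\bar g$ and the square of the $X$ norm are multiplied by the same factor. Let $\mathcal Q$ be the family of the unit cubes which meet $E\cap\operatorname{supp}\chi$, and let $f_\Box:=\|f\|_{L^p(E\cap\Box)}\le1$. By the differential inequality and \eqref{moser},
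$$
\|F\|_{L^{p/2}(\Box)}\lesssim f_\Box\,\|e^\Phi u\|_{L^2(\Box^*)}\,.
$$
Here $e^\Phi u$ can be replaced by $w$, up to a negligible error. Since $1/p+2/q=1$, Sobolev's embedding on each cube and Lemma \ref{cubes} give
$$
\Big|\int F\bar g\Big|\lesssim\sum_{\Box\in\mathcal Q}f_\Box\|w\|_{L^2(\Box^*)}\|g\|_{H^1(\Box^*)}
\lesssim\Big(L^\sigma\sum_{\Box}f_\Box^p\Big)^{1/p}\|w\|_{\tilde X}\|g\|_{\tilde X}\,,
$$
up to a negligible multiple of $\|g\|_{\tilde X}$. Returning to the original variables and using Lemma \ref{carl}, one obtains
$$
\|w\|_X\lesssim N^2\Big(T^\delta L^\sigma\int_Ef^p\Big)^{1/p}\|w\|_X+e^{-cN}\,.
$$
By \eqref{small}, $\|w\|_X$ is negligible. Then, by \eqref{moser}, $e^\Phi u$ is negligible in $L^\infty$ on a fixed neighborhood of $x_*$. This contradicts $(h+Q)(x_*)=0$.
\end{proof}

\section{Weights adapted to the coefficient and to the solution.}

By \eqref{expo}, we can fix $\theta$ and then $\alpha>0$, depending only on $n$ and $p$, such that
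\be\label{param}
\max\Big\{\delta,\frac14\Big\}<\theta\,,\qquad \mu:=\theta+\alpha<\frac12\,,\qquad \frac{n\delta-4}{n+2}+(5n+12)\,\alpha<0\,.
\ee
In particular $\alpha<1/20$. Let $\varphi\in C^\infty(\overline B_1)$ be strictly $2$-convex and let $\eta\in(0,1)$. We consider weights of the form
\be\label{weight}
\Phi(x)=M\varphi(x)+\eta M\int|x-z|^\alpha\,dm(z)+\zeta\cdot x\,,\qquad|\zeta|\le\eta M\,,
\ee
where $m$ is a probability measure on $B_1$ and $M$ is large. In the next two lemmas $x_0\in\overline B_{1/2}$ is given and $t=t(z):=|z-x_0|$. The constants do not depend on $M$, $m$, $\zeta$, $x_0$.

\begin{lemma}\label{wiman}
Suppose that $\min_{\partial B(x_0,r)}\Phi\le\Phi(x_0)+\log(2\kappa)$ for all $0<r\le1/4$. Then, setting $r_1:=M^{-1/\mu}$,
$$
\int\max\{t,r_1\}^{-\theta}dm\lesssim1\,.
$$
In particular, $m(B(x_0,r))\lesssim r^\theta$ for all $r\ge r_1$.
\end{lemma}

\begin{proof}
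Since $|x-z|\ge|t-r|$ for $x\in\partial B(x_0,r)$, the hypothesis gives
$$
\int\big(|t-r|^\alpha-t^\alpha\big)\,dm\lesssim r+\frac1M\,,\qquad r\le\frac14\,.
$$
For every $r>0$ the integrand is bounded in modulus by $r^\alpha$. Multiply by $r^{-1-\mu}$ and integrate over $r\ge r_1$. Since $\alpha<\mu<1$ and $r_1^{-\mu}=M$, one gets
$$
\int t^{-\theta}J(r_1/t)\,dm\lesssim1\,,\qquad J(s):=\int_s^\infty\big(|1-r|^\alpha-1\big)\frac{dr}{r^{1+\mu}}\,.
$$
By $y^\alpha-1\ge\alpha\log y$ and $\mu<1/2$,
$$
J(0)\ge\alpha\int_0^\infty\log|1-r|\,\frac{dr}{r^{1+\mu}}=\frac{\alpha\pi}{\mu}\cot(\pi\mu)>0\,.
$$
The integrand defining $J$ is negative on $(0,2)$ and positive on $(2,\infty)$. Hence $J(s)\ge J(0)$ for $s\le2$, while $J(s)\gtrsim s^{-\theta}$ for $s\ge2$. Thus $t^{-\theta}J(r_1/t)\gtrsim\max\{t,r_1\}^{-\theta}$.
\end{proof}

The convexity and the slope of $\Phi$ at scale $r$ around $x_0$ are measured by
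$$
\cN(r):=Mr^2\Big(1+\int\max\{t,r\}^{\alpha-2}dm\Big)\,,\qquad
\cT(r):=Mr\Big(1+\int\max\{t,r\}^{\alpha-1}dm\Big)\,.
$$
The function $\cN$ is continuous and increasing, and
\be\label{NT}
Mr^\alpha\,m(B(x_0,r))\le\cN(r)\lesssim\cT(r)\lesssim M\,,\qquad 0<r\le2\,.
\ee

\begin{lemma}\label{resc}
There is $c_1>0$ such that, for $0<r\le1/8$ and $|y|\le2$,
$$
\Phi(x_0+ry)=\Phi(x_0)+v\cdot y+\cN(r)\,\psi(y)\,,
$$
where $|v|\lesssim\cT(r)$, $\psi(0)=0$, $\|\psi\|_{C^\alpha(\overline B_2)}\lesssim1$ and $\psi-c_1|y|^2$ is $2$-convex.
\end{lemma}

\begin{proof}
As a function of $y$, the contribution to $\Phi$ of the set $\{t<4r\}$ has $C^\alpha$ seminorm at most $Mr^\alpha m(B(x_0,4r))\lesssim\cN(r)$. The rest of $\Phi$ is smooth on $\overline B_2$, with gradient $O(\cT(r))$ and Hessian $O(\cN(r))$. We let $v$ be its gradient at $y=0$. Finally, $|x|^\alpha\in W^{2,1}_{loc}(\R^n)$ and, denoting by $x_\Pi$ the projection of $x$ onto $\Pi$,
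$$
\tr_\Pi\nabla^2|x|^\alpha=\alpha|x|^{\alpha-2}\Big(2-(2-\alpha)\frac{|x_\Pi|^2}{|x|^2}\Big)\ge\alpha^2|x|^{\alpha-2}\,.
$$
Since $|x_0+ry-z|\le3\max\{t,r\}$ and $\varphi$ is strictly $2$-convex, this gives $\tr_\Pi\nabla_y^2\Phi\gtrsim\cN(r)$.
\end{proof}

The vector $\zeta$ is chosen by means of the following variant of Wolff's lemma \cite[Lemma 1]{W}. We need to control a whole superlevel set, instead of a set carrying half of a measure, and we can afford the loss of a small power.

\begin{lemma}\label{wolff}
Let $h:\overline B_1\to[-\infty,\infty)$ be a Borel function, bounded from above and not identically $-\infty$. Let $\epsilon>0$, $2\le N\le R$ and
$$
F(\zeta):=\sup_x\,(h(x)+\zeta\cdot x)\,,\qquad E_\zeta:=\{x\in\overline B_1:h(x)+\zeta\cdot x\ge F(\zeta)-N\}\,.
$$
Then, for any probability measure $m$, there are $\zeta\in\overline B_R$ and an ellipsoid $K\supseteq E_\zeta$, whose semi-axes are at least $N/R$, such that
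$$
m(E_\zeta)\,|K|\le C_{n,\epsilon}\,N^nR^{\epsilon-n}\,.
$$
\end{lemma}

\begin{proof}
The function $F$ is convex and $1$-Lipschitz. For $x\in\overline B_1$ and $\zeta\in\overline B_R$ we set
$$
G_x(\zeta):=F(\zeta)-x\cdot\zeta-\min_{\zeta'\in\overline B_R}\big(F(\zeta')-x\cdot\zeta'\big)\,.
$$
The convex set $\{G_x\le N\}\subseteq\overline B_R$ has volume between $c_nN^n$ and $C_nR^n$. Let $\cE_x$ be its John ellipsoid and let $\zeta_x$ be the center of $\cE_x$. Dilating ellipsoids about their centers, one has $\cE_x\subseteq\{G_x\le N\}\subseteq n\cE_x$. By the convexity of $G_x$, one also has $\{G_x\le4N\}\subseteq8n\cE_x$.

Let $y\in E_{\zeta_x}$. Then $F(\zeta)\ge F(\zeta_x)+(\zeta-\zeta_x)\cdot y-N$ for every $\zeta$. This gives $G_y(\zeta_x)\le N$ and, for $\zeta\in\cE_x$,
$$
(\zeta-\zeta_x)\cdot(y-x)\le G_x(\zeta)-G_x(\zeta_x)+N\le2N\,.
$$
Therefore
$$
E_{\zeta_x}\subseteq K_x:=x+2N(\cE_x-\zeta_x)^\circ\,,
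$$
where ${}^\circ$ denotes the polar body. The ellipsoid $K_x$ has volume $C_nN^n/|\cE_x|$ and semi-axes at least $2N/R$. By the symmetry of $\cE_x$, one has $|(\zeta-\zeta_x)\cdot(y-x)|\le2N$ on $\cE_x$. Hence $G_y\le4N$ on $\cE_x$, and so
\be\label{incl}
y\in E_{\zeta_x}\quad\Longrightarrow\quad\cE_x\subseteq8n\,\cE_y\,.
\ee

We call $x$ {\it regular} if $|\cE_y|\le R^{\epsilon/n}|\cE_x|$ for all $y\in E_{\zeta_x}$. Any $\zeta\in\overline B_R$ belongs to $n\cE_x$, where $x$ is a subgradient of $F$ at $\zeta$. If $x$ is not regular, we replace it by a point $y$ which violates the definition. Since the volume grows by a factor $R^{\epsilon/n}$ each time, a regular point is reached after at most $C_{n,\epsilon}$ steps. By \eqref{incl}, the ellipsoids $C_{n,\epsilon}\cE_x$, with $x$ regular, cover $\overline B_R$.

If $m(E_{\zeta_x})=0$ for some regular $x$, we are done. Otherwise, take a maximal family of regular points $x_j$ such that the sets $E_j:=E_{\zeta_{x_j}}$ are pairwise disjoint. This family is at most countable. For any regular $x$ there are $j$ and $y\in E_{\zeta_x}\cap E_j$. By \eqref{incl}, $8n\cE_y$ contains both $\cE_x$ and $\cE_{x_j}$, and its volume is $O(R^{\epsilon/n}|\cE_{x_j}|)$. Mapping $\cE_{x_j}$ affinely onto a ball, one sees that $8n\cE_y\subseteq C_nR^{\epsilon/n}\cE_{x_j}$. Thus the ellipsoids $C_{n,\epsilon}R^{\epsilon/n}\cE_{x_j}$ cover $\overline B_R$, and $\sum_j|\cE_{x_j}|\gtrsim R^{n-\epsilon}$. Since $\sum_jm(E_j)\le1$, there is $j$ such that $m(E_j)\lesssim R^{\epsilon-n}|\cE_{x_j}|$. We take $\zeta=\zeta_{x_j}$ and $K=K_{x_j}$.
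\end{proof}

\section{Unique continuation for the differential inequality.}

The main step is the following weighted maximum principle.

\begin{lemma}\label{key}
Let $\varphi\in C^\infty(\overline B_1)$ be strictly $2$-convex, let $c\in(0,1)$ and $\Lambda>0$. There is $M_0$ such that
\be\label{wmp}
\|e^{M\varphi}u\|_{L^\infty(B_{1/2})}\le e^{cM}\,\|e^{M\varphi}u\|_{L^\infty(B_1\setminus B_{1/2})}
\ee
whenever $M\ge M_0$, $\|f\|_p\le\Lambda$ and $u\in\cS(B_1,f)$.
\end{lemma}

\begin{proof}
Given $\beta\ge0$, a {\it counterexample of order $\beta$} consists of some $\varphi$ and $c$ as in the statement and of sequences $M_k\to\infty$, $u_k\in\cS(B_1,f_k)$ which violate \eqref{wmp} and satisfy
$$
\int_{B_1}f_k^p\lesssim M_k^{-\beta}\,.
$$
We have to show that there is no counterexample of order $0$. Since $\alpha$ and $\theta$ depend only on $n$ and $p$, this follows from two claims:
\begin{itemize}
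\item[(i)] there is no counterexample of order $\beta>n+5$;
\item[(ii)] a counterexample of order $\beta$ yields one of order $\beta+\alpha(\theta-\delta)$.
\end{itemize}
Let a counterexample of order $\beta$ be given. We drop the index $k$ and pass to subsequences when needed.

{\it Step 1: the weight.} Let $m$ be the measure $f^pdx$, normalized to have mass one. If $f=0$, we take the normalized Lebesgue measure. Set
$$
\eta:=\frac c{10}\,,\qquad N:=(\log M)^2\,,\qquad\rho:=M^{-1/\alpha}\,.
$$
Any weight of the form \eqref{weight} has bounded oscillation on balls of radius $\rho$. Let $\Phi_0$ be the one with $\zeta=0$. We apply Lemma \ref{wolff}, with $R=\eta M$ and $\epsilon=\alpha$, to the lower semicontinuous function
$$
h(x):=\log\|e^{\Phi_0}u\|_{L^\infty(B(x,\rho)\cap B_1)}\,.
$$
This gives $\zeta$, a set $E:=E_\zeta$ and an ellipsoid $K\supseteq E$, with semi-axes at least $1/M$, such that
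\be\label{EK}
m(E)\,|K|\lesssim M^{2\alpha-n}\,.
\ee
Let $\Phi:=\Phi_0+\zeta\cdot x$ and normalize $u$ by $\|e^\Phi u\|_{L^\infty(B_1)}=2$. Then $F(\zeta)=O(1)$. Hence $e^\Phi|u|\lesssim e^{-N}$ on $B(x,\rho)$ for every $x\in B_{3/4}\setminus E$. Cover $B_{3/4}\setminus E$ by $O(\rho^{-n})$ balls of radius $\rho/2$ centered in this set, and use \eqref{grad} and the differential inequality on each of them. One obtains
\be\label{off}
\|e^\Phi\Delta u\|_{L^{p/2}(B_{3/4}\setminus E)}\le M^Ce^{-N}\,.
\ee

{\it Step 2: the maximum point.} Let $x_0$ be a Lebesgue point of $u$ such that $e^{\Phi(x_0)}|u(x_0)|\ge1$. The oscillation of $\Phi-M\varphi$ is at most $4\eta M$ and \eqref{wmp} fails, so $x_0\in\overline B_{1/2}$ for large $M$. By \eqref{MP},
$$
e^{-\Phi(x_0)}\le|u(x_0)|\le2\kappa\max_{\partial B(x_0,r)}e^{-\Phi}\,,\qquad r\le\frac14\,.
$$
Thus Lemma \ref{wiman} applies. It gives $\cN(r_1)\lesssim Mr_1^2+Mr_1^{\mu}\lesssim1$. Hence there is $\ell$ such that
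$$
\cN(\ell)=N\,,\qquad M^{-4}\le r_1\le\ell\le(N/M)^{1/2}\,.
$$
Rescale $B(x_0,\ell)$ to $B_1$, let $v$ and $\psi$ be given by Lemma \ref{resc} with $r=\ell$, and set $T:=N+|v|$. By \eqref{NT}, $T\lesssim\cT(\ell)\lesssim M$, so that $\log T=o(N)$. By the Arzel\`a--Ascoli theorem, a subsequence of the functions $\psi$ converges uniformly to a strictly $2$-convex function. By \eqref{off} and the choice of $x_0$, the rescalings of $e^{\Phi(x_0)}u$ and of $E\cap B(x_0,\ell)$ satisfy \eqref{peak}.

Let $L$ be the number of lattice cubes of side $\ell/T$ which meet $E\cap B(x_0,\ell)$. By \eqref{scal} and Lemma \ref{local}, we reach a contradiction whenever both
\be\label{two}
M^{-\beta}\Big(\frac T\ell\Big)^{\delta}m(B(x_0,\ell))\qquad\text{and}\qquad M^{-\beta}\Big(\frac T\ell\Big)^{\delta}L^\sigma\,m(E\cap B(x_0,\ell))
\ee
are bounded by a negative power of $M$. Since $T/\ell\lesssim M^5$ and $L\lesssim M^n$, this proves (i).

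{\it Step 3: the weight is steep at some scale.} Let
$$
g:=\max_{\ell\le r\le2}\ \frac{\cN(r)}{Mr^{1-\alpha}}\ge1\,,
$$
and let $r_*$ be a point where the maximum is attained. By \eqref{NT}, $m(B(x_0,s))\le g\,s^{1-2\alpha}$ for $\ell\le s\le2$. Summing over dyadic shells, one gets
\be\label{slope}
\cT(r)\lesssim g\,Mr^{1-\alpha}\,,\qquad\ell\le r\le1\,.
\ee
We claim that $g>M^\alpha$ for large $M$. Suppose that $g\le M^\alpha$ along a subsequence. Since $\ell\ge M^{-4}$, the bounds \eqref{slope} and \eqref{NT} give
$$
\frac T\ell\lesssim M^{1+5\alpha}\,,\qquad m(B(x_0,\ell))\le\frac N{M\ell^\alpha}\lesssim M^{-1+5\alpha}\,.
$$
The first quantity in \eqref{two} is then $O(M^{\delta-1+10\alpha})$, and $\delta-1+10\alpha<0$. Since the semi-axes of $K$ are at least $1/M$, one has $L\lesssim|K|M^{n(1+5\alpha)}$. By \eqref{EK}, $L\,m(E)\lesssim M^{(5n+2)\alpha}$. Hence the second quantity in \eqref{two} is at most
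$$
\Big(\frac T\ell\Big)^\delta\big(L\,m(E)\big)^\sigma\,m(B(x_0,\ell))^{1-\sigma}\lesssim M^{\delta-(1-\sigma)+(5n+12)\alpha}\,.
$$
This exponent is negative by \eqref{expo} and \eqref{param}. So Step 2 gives a contradiction, and the claim is proved.

{\it Step 4: a new counterexample.} Set
$$
M':=\cN(r_*)\,,\qquad u'(y):=e^{\Phi(x_0)}u(x_0+r_*y)\,,\qquad f'(y):=r_*f(x_0+r_*y)\,.
$$
One has $N\le M'\lesssim M$, so that $M'\to\infty$. From $M'=gMr_*^{1-\alpha}$ and $g>M^\alpha$ it follows that $r_*\lesssim M^{-\alpha}$. By \eqref{scal} and Lemma \ref{wiman},
$$
\int_{B_1}(f')^p\lesssim M^{-\beta}\,r_*^{\theta-\delta}\lesssim M^{-\beta-\alpha(\theta-\delta)}\lesssim(M')^{-\beta-\alpha(\theta-\delta)}\,.
$$
By \eqref{slope}, $\cT(r_*)\lesssim M'$. By Lemma \ref{resc}, a subsequence of $(\Phi(x_0+r_*y)-\Phi(x_0))/M'$ therefore converges uniformly on $\overline B_2$ to a function $\psi_\infty$ such that $\psi_\infty-c_1|y|^2$ is $2$-convex. We can suppose that $c_1<1$.

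Let $\varphi'\in C^\infty(\overline B_1)$ be a mollification of $\psi_\infty-\frac{c_1}2|y|^2$ which differs from this function by less than $c_1/100$. Then $\varphi'$ is strictly $2$-convex. Recall that $e^\Phi|u|$ is at least $1$ at $x_0$ and at most $2$ almost everywhere. Hence, for large $M'$,
$$
\|e^{M'\varphi'}u'\|_{L^\infty(B_{1/2})}\ge e^{-c_1M'/50}\,,\qquad
\|e^{M'\varphi'}u'\|_{L^\infty(B_1\setminus B_{1/2})}\le2\,e^{c_1M'/50-c_1M'/8}\,.
$$
Thus $u'\in\cS(B_1,f')$ violates \eqref{wmp} with $\varphi'$, $M'$ and $c_1/16$ in place of $\varphi$, $M$ and $c$. This proves (ii).
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\Omega\subseteq\R^n$, $n\ge3$, be open and connected, let $\omega\subseteq\Omega$ be open and non-empty, and let $D\subset\Omega$ be compact. Let $0\le f\in L^p(\Omega)$, with $p>n-\min\{1/2,4/n\}$. Suppose that $u\in L^\infty(\Omega)\cap H^1_{loc}(\Omega)$ obeys \eqref{MP}, that $\Delta u\in L^1_{loc}(\Omega)$ and that $|\Delta u|\le f|\nabla u|+f^2|u|$ a.e. Then
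$$
\|u\|_{L^\infty(D)}\le C\,\|u\|_{L^\infty(\omega)}^\vartheta\,\|u\|_{L^\infty(\Omega)}^{1-\vartheta}\,.
$$
Here $\vartheta\in(0,1)$ depends only on $\omega$, $D$, $\Omega$, while $C$ also depends on $p$, $\kappa$ and on an upper bound for $\|f\|_p$. In particular,
$$
u|_\omega=0\quad\Longrightarrow\quad u=0\,.
$$
\end{theorem}

\begin{proof}
By scaling and a chain of balls, it suffices to prove the estimate for $\Omega=B_4$, $\omega=B_1$ and $D=\overline B_{1+1/256}$. Decreasing $p$ and using Remark \ref{boot}, we can suppose that $p\in(p_n,n)$ and $u\in\cS(B_4,f)$. Let $\|u\|_{L^\infty(B_4)}=1$ and $\varepsilon:=\|u\|_{L^\infty(B_1)}$.

Consider the Kelvin transform $\tilde u(x):=|x|^{2-n}u(x/|x|^2)$ on $B(e,1/2)$, where $e$ is any unit vector. It satisfies the differential inequality with coefficient $C(1+f(x/|x|^2))$. Since the inversion maps the balls contained in $B(e,1/2)$ onto balls, $\tilde u$ obeys \eqref{MP} with constant $C\kappa$. Moreover $|\tilde u|\lesssim1$, and $|\tilde u|\lesssim\varepsilon$ where $|x|\ge1$.

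Apply Lemma \ref{key}, rescaled to $B(e,1/2)$, with $c=1/256$ and
$$
\varphi(x):=e\cdot(x-e)+\tfrac14|x-e|^2\,.
$$
One has $\varphi\le1$ on $B(e,1/2)$. Where $|x|\le1$ one has $\varphi\le-\frac14|x-e|^2$, which is at most $-1/64$ on the shell $1/4\le|x-e|<1/2$. Finally $\varphi\ge-1/256$ on $B(e,1/256)$. Hence
$$
\|\tilde u\|_{L^\infty(B(e,1/256))}\lesssim\exp(-M/128)+\varepsilon\exp(2M)\,,\qquad M\ge M_0\,.
$$
Optimizing in $M$, the left-hand side is $O(\varepsilon^{1/257})$. Since $e$ is arbitrary, the proof is complete.
\end{proof}

\begin{remark}
By the examples in \cite{KT2}, hypothesis \eqref{MP} cannot be removed for any $p<n$. The restriction $\delta<1/2$ comes from Lemma \ref{wiman}, and the restriction $\delta<4/n$ from Step 3 in the proof of Lemma \ref{key}. In particular $p_n=n-1/2$ for $3\le n\le8$. We make no assertion about $p\le p_n$, nor about continuation from a zero of infinite order.
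\end{remark}

\section{Unique continuation for the magnetic and acoustic equations.}

Let $p>p_n$. We make the following hypotheses on the coefficients in \eqref{eq}:
\be\label{H1}
\gamma>0\,,\qquad\gamma\,,\ \frac1\gamma\in L^\infty_{loc}(\Omega)\,,\qquad\gamma\in W^{1,p}_{loc}(\Omega)\,,
\ee
\be\label{H2}
A\,,\ b\in L^p_{loc}(\Omega;\R^n)\,,\qquad\nabla\cdot b=0\,,
\ee
\be\label{H3}
V\in L^{p/2}_{loc}(\Omega;\mathbb C)\,,\qquad(\operatorname{Re}V)_-\in L^s_{loc}(\Omega)\quad\text{for some }s>n/2\,.
\ee

\begin{theorem}\label{appl}
Let $\Omega\subseteq\R^n$, $n\ge3$, be open and connected, and assume \eqref{H1}, \eqref{H2}, \eqref{H3}. If a weak solution $u\in H^1_{loc}(\Omega)\cap L^\infty_{loc}(\Omega)$ of \eqref{eq} vanishes on a non-empty open set, then $u=0$.
\end{theorem}

\begin{proof}
We can suppose that $p<n$. By connectedness, it suffices to show that every point of $\Omega$ is the center of a ball on which Theorem \ref{main} applies to a function with the same modulus as $u$.

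After cutting off $A$, the Helmholtz decomposition in $L^p$ gives $A=A'+\nabla\phi$, with $\nabla\cdot A'=0$ and $\phi\in W^{1,p}_{loc}$ real. Replacing $u$ by $e^{-i\phi}u\in H^1_{loc}\cap L^\infty_{loc}$, we can suppose that $\nabla\cdot A=0$. Since $p>2$, compactly supported functions in $H^1\cap L^\infty$ are admissible test functions, by mollification and dominated convergence. Testing with $\chi/\gamma$, $\chi\in C_c^\infty$, one gets
$$
\Delta u=2iA\cdot\nabla u+|A|^2u+\frac1\gamma\Big(-\nabla\gamma\cdot(\nabla-iA)u+b\cdot\nabla u+Vu\Big)\,.
$$
This gives \eqref{ineq}, with $f\in L^p_{loc}$.

It remains to check \eqref{MP}. Let $\chi\ge0$ and $w_\epsilon:=(|u|^2+\epsilon^2)^{1/2}$. One has $w_\epsilon\nabla w_\epsilon=\operatorname{Re}(\bar u\,(\nabla-iA)u)$, and so $|\nabla w_\epsilon|\le|(\nabla-iA)u|$. Testing with $\chi u/w_\epsilon$, taking real parts and letting $\epsilon\downarrow0$, one obtains Kato's inequality for $w:=|u|$:
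$$
\int\gamma\,\nabla w\cdot\nabla\chi+\int(b\cdot\nabla w)\,\chi\le\int(\operatorname{Re}V)_-\,w\,\chi\,.
$$
Let $B$ be a ball of radius $r$. For $\lambda\ge\|w|_{\partial B}\|_\infty$, take $\chi=(w-\lambda)_+\in H^1_0(B)\cap L^\infty(B)$. The drift term equals $\frac12\int b\cdot\nabla(\chi^2)$, which vanishes. Stampacchia's level set argument (see \cite[Section 4]{St}) then gives
$$
\|w\|_{L^\infty(B)}\le\|w|_{\partial B}\|_\infty+Cr^{2-n/s}\,\|(\operatorname{Re}V)_-\|_{L^s(B)}\,\|w\|_{L^\infty(B)}\,.
$$
Hence \eqref{MP} holds with $\kappa=2$ inside any sufficiently small ball.
\end{proof}

\begin{remark}\label{dg}
If $A=b=0$ and $V\in L^s_{loc}$, $s>n/2$, then every weak solution in $H^1_{loc}$ is locally bounded, by the De Giorgi--Moser estimate. Thus Theorem \ref{appl} covers all weak solutions of the conductivity equation and of the acoustic equation.
\end{remark}

We conclude with the consequence for acoustic scattering by a medium with density $\varrho$ and sound speed $\mathsf c$.

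\begin{corollary}
Let $\varrho$ and $\mathsf c$ be measurable functions on $\R^n$, bounded between two positive constants and equal to $1$ outside a ball. Suppose that $\varrho\in W^{1,p}_{loc}(\R^n)$, $p>p_n$, and let $k>0$. Then the equation
$$
\nabla\cdot\Big(\frac1\varrho\,\nabla u\Big)+\frac{k^2}{\varrho\,\mathsf c^2}\,u=0
$$
has no non-trivial solution in $H^1(\R^n)$. Moreover, for every entire solution $u^{in}$ of $(\Delta+k^2)u^{in}=0$, it has exactly one solution $u\in H^1_{loc}(\R^n)$ such that $u-u^{in}$ satisfies the outgoing Sommerfeld condition.
\end{corollary}

\begin{proof}
Let $u$ be a solution which is either square integrable or outgoing. Since the coefficients are real, $\operatorname{Im}\int_{\partial B_R}\bar u\,\partial_\nu u=0$ for large $R$. In both cases Rellich's lemma (see \cite[Chapter 9]{M}) shows that $u$ vanishes outside a ball. Then $u=0$, by Theorem \ref{appl} and Remark \ref{dg}. This proves the first assertion and uniqueness. The variational formulation of the scattering problem in $H^1(B_R)$, with the exterior Dirichlet-to-Neumann map on $\partial B_R$, is a compact perturbation of a coercive problem. Existence therefore follows from the Fredholm alternative.
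\end{proof}

\end{document}
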